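# CHOW QUOTIENTS OF GRASSMANNIANS: THE VIRTUAL CLASS FOR LINE ARRANGEMENTS

Claude

*Autonomous unpublished manuscript*

**Contents:**

**Introduction.**

**Chapter 0. Toric families and obstruction bundles.**
0.1. Saturated families. 0.2. Retractions. 0.3. Obstruction bundles.

**Chapter 1. Families of Lie complexes.**
1.1. Lafforgue's space. 1.2. The normal bundle of the Grassmannian. 1.3. Filtration of the tautological bundle.

**Chapter 2. Removing a hyperplane.**
2.1. Passage to a flag variety. 2.2. Retraction to a tropical line. 2.3. The virtual class.

**Chapter 3. The formula for the virtual class.**
3.1. The piecewise polynomial $P_{k,n}$. 3.2. The recursion.

**Chapter 4. Smoothing and realizability.**
4.1. Strata of the expected dimension. 4.2. Maximal cones of the Dressian.

**References.**

## Introduction.

Let $X(k,n)$ be the space of projective equivalence classes of $n$ hyperplanes in general position in $P^{k-1}$. Kapranov [12] compactified it by the Chow quotient $G(k,n)//H$ of the Grassmannian by a maximal torus, and proved that for $k=2$ one obtains $\overline M_{0,n}$. Two properties make $\overline M_{0,n}$ useful in enumerative geometry. It is smooth with normal crossing boundary, and its intersection numbers are computed combinatorially, in the same way over every field.

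For $k=3$ the first property fails as badly as possible. Lafforgue [15] and Keel and Tevelev [13] found arbitrary singularities in the boundary strata. The moduli space of stable arrangements has extra components [8], and the tropical Grassmannian depends on the characteristic [9]. Fink, Nabijou and Silversmith [4] single out the lack of a good compactification as the main obstacle to an enumerative theory.

We show that for lines in the plane, and for every $n$, both properties survive in the virtual sense.

Let $\mathcal A=\mathcal A_{k,n}$ be the toric variety of the secondary polytope of the hypersimplex $\Delta(k,n)$. Its points give broken toric varieties in the Plücker space. Those lying in the Grassmannian form a closed subscheme $\Omega\subset\mathcal A$, *Lafforgue's space*, which parametrizes stable hyperplane arrangements. It meets the open torus in $X(k,n)$. The closure $\overline X$ of $X(k,n)$ maps finitely and birationally onto the Chow quotient. The cones of the secondary fan which give matroid decompositions form the *Dressian* $\mathrm{Dr}(k,n)$.

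**Theorem A.** *Let $k\le 3$. The conormal sheaf of $\Omega$ in $\mathcal A$ is canonically a quotient of a vector bundle whose rank is the codimension of $X(k,n)$. Hence $\Omega$ has a canonical $S_n$-invariant virtual class of dimension $\dim X(k,n)$.*

This structure also defines a balanced integral weight $\mathbf t_{k,n}$ on the cones of $\mathrm{Dr}(k,n)$ of dimension $\dim X(k,n)$. We call it the *virtual tropical Grassmannian*. Our main result computes it.

**Theorem B.** *For $k=2,3$ and $n\ge k+2$,*
$$\mathbf t_{k,n}=P_{k,n}\cdot \mathbf t_{k,n-1}\cdot\mathbf t_{k-1,n-1}.$$
*The last two factors are pulled back by deletion of, and restriction to, the last hyperplane. The factor $P_{k,n}$ is the piecewise polynomial (3.1.2), built from the critical values of at most six explicit functions on a tree. In particular $\mathbf t_{3,n}$ does not depend on the ground field.*

So the virtual intersection numbers are combinatorial, although the strata of $\Omega$ encode arbitrary systems of polynomial equations. There are also consequences in whose statement nothing is virtual. Call $w\in \mathrm{Dr}(3,n)$ *trivalent* if the minimum in each three-term tropical Plücker relation is attained exactly twice.

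**Theorem C.** *a) Every component of the space $\Omega$ for $n$ lines has dimension at least $2n-8$. A stable line arrangement at which its stratum has the expected dimension is smoothable.*

*b) On a maximal cone of $\mathrm{Dr}(3,n)$ of dimension $2n-8$, the multiplicity of the actual tropical Grassmannian is the same in every characteristic, and is given by Theorem B.*

*c) The cone of a trivalent tropical plane has dimension at least $2n-8$. If equality holds, the plane is realizable in every characteristic.*

Part c) is a two-dimensional counterpart of the lifting theorem for rational tropical curves [17].

The proof removes one line at a time. The condition for putting the line back is the vanishing of a section of a bundle on a broken toric variety of dimension $n-2$. We show that the torus-invariant cohomology of this bundle can be computed on a tree, the tropical line. This kills the higher cohomology and gives the Chern classes at the same time.

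The virtual formalism is that of [1,14,16]. Virtual classes on moduli of stable surfaces are studied by Jiang [11], and logarithmic deformation theory of surfaces makes Theorem A plausible. The comparison of a broken toric variety with its visible contour, of which §2.2 is a tropical version, comes from [8,12]. Section 2.1 is a toric case of the argument of Teleman [21]. Piecewise linear Chern roots of tautological bundles come from [2], and the description of virtual classes by piecewise polynomials follows the example of [10]. Ranganathan and Usatine [19] found another setting in which virtual classes depend only on a matroid, namely rational curves in a wonderful model.

The results have two limits. We do not construct a smooth compactification, and the virtual class may differ from $[\overline X]$ by boundary terms. Also, the method covers $k\le3$ and, by duality, $n-k\le 3$, but proves nothing for $4\le k\le n-4$.

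We work over an algebraically closed field $K$ of any characteristic.

## Chapter 0. TORIC FAMILIES AND OBSTRUCTION BUNDLES.

### (0.1) Saturated families.

(0.1.1) Toric varieties are normal. Let $\mathcal Y$ have fan $\Delta$, and let $\psi$ be a function on $|\Delta|$ which is integral and linear on each cone. We denote by $\mathcal O(\psi)$ the line bundle whose sections over the chart of a cone $\tau$ are spanned by the characters $\mu$ with $\mu\ge\psi$ on $\tau$. Its cohomology in weight $\mu$ is given by Demazure's formula ([5], §3.5):
$$H^i(\mathcal Y,\mathcal O(\psi))_\mu=H^i\big(|\Delta|,\{\psi>\mu\};K\big).\tag{0.1.2}$$

(0.1.3) Let $A$ be a toric variety with fan $\Sigma$ in a real vector space $W$. Write $A_\sigma$ and $O_\sigma$ for the chart and the orbit of $\sigma\in\Sigma$. Let $H$ be a torus with real cocharacter space $\mathfrak h$.

Consider a fan $\Delta$ with support $|\Sigma|\times\mathfrak h$, each cone of which projects *onto* a cone of $\Sigma$. It defines a proper equidimensional morphism $\pi:\mathcal Y\to A$, with $H$ acting along the fibers. For $w$ in the relative interior of $\sigma$, the cones over $\sigma$ cut out a polyhedral decomposition $\Delta_w$ of $\mathfrak h$. Its vertices are linear functions of $w$.

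We call the family *saturated* if all these linear functions are integral. For an $A$-scheme $B$ put $\mathcal Y_B=\mathcal Y\times_AB$.

**(0.1.4) Lemma.** *a) A saturated family is flat with reduced fibers. Its pullback by a toric morphism is the saturated family of the pulled back fan. A fiber over $O_\sigma$ consists of $H$-orbits indexed by the cells of $\Delta_w$, and its components correspond to the vertices.*

*b) Let $g:\mathcal Y_1\to\mathcal Y_2$ be a morphism of saturated families over $A$, induced by a surjection $H_1\to H_2$ with connected kernel. Then $Rg_*\mathcal O=\mathcal O$, and this remains true after any base change $B\to A$.*

*c) An open subset of $\mathcal Y_B$ meeting every component of every fiber is schematically dense.*

*Proof:* a) Let $\tau$ be a cone over $\sigma$, and $u$ a character of $H$. If $u$ is bounded below on the cell $\tau_w$, its minimum is attained at a vertex which can be chosen independently of $w$. So the minimum is an integral linear function of $w$.

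The weight $u$ part of the coordinate ring of the chart of $\tau$ is therefore free of rank one over $\mathcal O(A_\sigma)$, with a monomial generator $\xi_u$. For other $u$ it is zero. This gives flatness and compatibility with toric base change. Since $\xi_u^j=\xi_{ju}$ up to a unit, the fibers are reduced. The lattice of $\tau$ surjects onto that of $\sigma$, so the fibers of $O_\tau\to O_\sigma$ are single $H$-orbits.

b) The preimage of a cone is convex, so (0.1.2) gives $Rg_*\mathcal O=\mathcal O$. Over a chart of $\mathcal Y_2$ this says that an augmented Čech complex is exact. It is a bounded complex of flat $\mathcal O_A$-modules, so it stays exact after base change.

c) This holds for flat morphisms with reduced fibers ([7], §11.10). $\square$

### (0.2) Retractions.

**(0.2.1) Lemma.** *Let $\Delta'\subset\Delta''$ be subfans of the fan of a saturated family over $A_\sigma$, and $U'\subset U''$ the corresponding open subvarieties. Let $\psi$ be as in (0.1.1). Suppose $|\Delta''|$ admits a deformation retraction onto $|\Delta'|$ which preserves $w$ and along which $\psi$ does not decrease. Then for every affine $A_\sigma$-scheme $B$ the restriction*
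$$H^i(U''_B,\mathcal O(\psi))^H\longrightarrow H^i(U'_B,\mathcal O(\psi))^H$$
*is an isomorphism for all $i$.*

*Proof:* The $H$-invariant part is the sum of the weight spaces for those $\mu$ which depend only on $w$. For such $\mu$ the retraction preserves $\{\psi>\mu\}$. So (0.1.2) gives the assertion for $B=A_\sigma$. The cone of the restriction map of invariant Čech complexes is then a bounded exact complex of flat modules, and stays exact after base change. $\square$

### (0.3) Obstruction bundles.

(0.3.1) Let $i:X\subset A$ be a closed subscheme with ideal $\mathcal I$. An *obstruction bundle* for $i$ is a vector bundle $E$ on $X$ with a surjection $E^*\to\mathcal I/\mathcal I^2$. It defines a virtual pullback $i^!$. For a variety $Z\to A$,
$$i^![Z]=\{c(E)\cap s(X\times_AZ,Z)\}_{\dim Z-\operatorname{rk}E}.$$
This operation respects rational equivalence, and commutes with proper pushforward, flat pullback and refined Gysin maps [16]. If $X$ is the zero scheme of a section of a bundle $F$ on $A$ and $E=F|_X$, then $i_*i^!$ is multiplication by $c_{\rm top}(F)$.

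We need the following form of the functoriality theorem of [14,16].

**(0.3.2) Lemma.** *Let $j:X\subset X'$, $i':X'\subset A$ and $i=i'j$ have obstruction bundles $F$, $E'$ and $E$. Suppose there is an exact sequence*
$$0\to F\to E\to E'|_X\to0$$
*whose dual inclusion $\iota:E'^*|_X\to E^*$ covers the natural map of conormal sheaves. Then $i^!=j^!i'^!$.*

*Proof:* The hypotheses are stable under base change, so we may assume $A$ is a variety and evaluate on $[A]$. Let $\mathcal I'$ be the ideal of $X'$, and let
$$M=\operatorname{Spec}\mathcal O_A[t,t^{-1}\mathcal I']$$
be the deformation of $A$ to the normal cone $C'$ of $X'$.

The ideal of $X\times\mathbb A^1$ in $M$ is generated by $\mathcal I$ and $t^{-1}\mathcal I'$. So its conormal sheaf is a quotient of the cokernel of
$$(\iota,-t):E'^*\to E^*\oplus E'^*.$$
This cokernel is a vector bundle with the rank and the Chern classes of $E^*$. The virtual pullback of $[M]$ is a class on $X\times\mathbb A^1$. Comparing its restrictions to $t=1$ and $t=0$ gives
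$$i^![A]=\{c(E)\cap s(X,C')\}_{\dim A-\operatorname{rk}E}.$$

The right side is the virtual pullback of $[C']$ along the embedding of $X$ into the total space of $E'$, with obstruction bundle $F\oplus E'$. On this total space $[C']$ is rationally equivalent to the flat pullback of $i'^![A]$. For a subvariety $Z\subset X'$, the same virtual pullback takes $[E'|_Z]$ to $j^![Z]$. The lemma follows. $\square$

## Chapter 1. FAMILIES OF LIE COMPLEXES.

### (1.1) Lafforgue's space.

(1.1.1) Let $1\le k<n$, and put
$$H=(K^*)^n/K^*,\qquad \mathfrak h=\mathbb R^n/\mathbb R(1,\dots,1),\qquad G=G(k,n)\subset\mathbb P=P(\Lambda^kK^n).$$
Denote by $S$ and $Q$ the tautological subbundle and quotient bundle on $G$. Denote by $N$ the normal bundle of $G$ in $\mathbb P$. Its rank is
$$c(k,n)=\binom nk-1-k(n-k).$$

For real numbers $w_I$ indexed by the $k$-subsets of $[n]=\{1,\dots,n\}$, and for $x\in\mathbb R^n$, put
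$$\phi(w,x)=\min_I\,(w_I+x_I),\qquad x_I=\sum_{i\in I}x_i.$$
Let $M(w,x)$ be the set of $I$ attaining the minimum. These sets are the cells of the regular decomposition of $\Delta(k,n)$ defined by $w$. We call $w$ *matroidal* if each of them is the set of bases of a matroid. This is equivalent to the three-term tropical Plücker relations [20].

(1.1.2) By a *base* we mean a toric variety $A$ with functions $z_I$ on its torus, each a nonzero constant times a character $w_I$, such that the decomposition defined by $w$ is constant on the relative interior of each cone.

The main example is $\mathcal A$. Its torus is the quotient of $(K^*)^{\binom nk}$ by the image of $(K^*)^n$, and we get the $z_I$ by splitting the quotient map. Two splittings differ, up to scalars, by a homomorphism to $H$, and lead to isomorphic families below. In the same way every base maps to $\mathcal A$.

The domains of linearity of $\phi$ over the cones of $A$ define a family $\pi:\mathcal Y\to A$ as in (0.1.3). The formula $(a,t)\mapsto(z_I(a)\prod_{i\in I}t_i)_I$ extends to an $H$-equivariant morphism $f:\mathcal Y\to\mathbb P$. On the orbit of the cell containing $x$ in its relative interior, the nonzero coordinates of $f$ are those in $M(w,x)$. We omit $f^*$ from the notation for bundles.

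Let $A^{\rm mat}\subset A$ be the open subvariety given by the matroidal cones.

**(1.1.3) Lemma.** *The family is saturated over $A^{\rm mat}$. The set of $a\in A$ whose fiber is mapped into $G$ is closed, and is contained in $A^{\rm mat}$.*

*Proof:* A vertex $x$ of $\Delta_w$ is determined by the equations $w_I+x_I=w_J+x_J$ for $I,J\in M(w,x)$. Any two bases of a matroid are joined by single exchanges. So the equations reduce to ones of the form $x_i-x_j=w_J-w_I$, and their solution is integral in $w$.

The morphism $\pi$ is equidimensional over a normal variety, hence open ([7], 14.4.4). The set in question is the complement of $\pi(f^{-1}(\mathbb P-G))$, so it is closed. Finally, the support of the Plücker vector of a subspace is a matroid. $\square$

**(1.1.4) Definition.** *Let $\Omega_A\subset A^{\rm mat}$ be the largest closed subscheme over which $f$ factors through $G$.*

Its ideal is generated by the coefficients of the local equations of $G$ in the bases $\xi_u$ of (0.1.4). So its formation commutes with change of base. By (1.1.3) it is closed in $A$. We write $\Omega=\Omega_{\mathcal A}$. Its intersection with the torus is the smooth variety $X(k,n)$.

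(1.1.5) We shall also use families defined by the common domains of linearity of several functions of the type $\phi$, associated with faces of the hypersimplex. Only finitely many such collections occur. Call a base *fine* if it is smooth and, for each collection, the projection of each common domain of linearity is a union of cones. Every base has a fine refinement.

Over a fine base all these families satisfy (0.1.3). They are saturated wherever the functions involved are matroidal, by the proof of (1.1.3). Passing to a refinement does not change the fibers of a saturated family. So statements about fibers may be proved over a fine base.

### (1.2) The normal bundle of the Grassmannian.

**(1.2.1) Lemma.** *Suppose $H^i(Y,N)^H=0$ for all $i>0$ and all fibers $Y$ over $\Omega_A$. Then $E=(\pi_*N)^H$ is a vector bundle on $\Omega_A$, commutes with base change, and is an obstruction bundle for $\Omega_A\subset A$.*

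*Proof:* The first two assertions are cohomology and base change, applied to a direct summand of $R\pi_*N$.

Let $\mathcal I$ be the ideal of $\Omega_A$. Pulling back the equations of $G$ gives, by flatness, an invariant homomorphism $N^*\to\pi^*(\mathcal I/\mathcal I^2)$. By base change this is a homomorphism $E^*\to\mathcal I/\mathcal I^2$. If its image is $\mathcal J/\mathcal I^2$, then the equations of $G$ pull back into $\mathcal J\mathcal O_{\mathcal Y}$. Hence $\mathcal J=\mathcal I$ by (1.1.4). $\square$

### (1.3) Filtration of the tautological bundle.

(1.3.1) For $0\le j\le k$ put
$$\phi_j(w,x)=\min_{I\supset[j]}\,(w_I+x_{I-[j]}),$$
so that $\phi_0=\phi$ and $\phi_k=w_{[k]}$. We call
$$\alpha_j=\phi_{j-1}-\phi_j,\qquad 1\le j\le k,$$
the *roots* of $w$.

Functions which, like these, change by a multiple of $t$ under $x\mapsto x+t(1,\dots,1)$ define line bundles equivariant for $(K^*)^n$. For instance $f^*\mathcal O(1)=\mathcal O(\phi)$. The trivial bundle spanned by the basis vector $e_l$ is $\mathcal O(-x_l)$.

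**(1.3.2) Lemma.** *If $w$ is matroidal, each root is a non-decreasing function of each $x_l$.*

*Proof:* The restriction of $w$ to a face of the hypersimplex is matroidal, so it suffices to treat $\alpha_1$. Let $x$ be generic, and let $I$ and $I'\ni1$ be the unique minimizers for $\phi_0$ and $\phi_1$.

If $1\in I$, then $I=I'$. Otherwise lower $x_1$ until $I'$ becomes a minimizer for $\phi_0$. At that point $M=\{I,I'\}$ is a matroid, so $I$ and $I'$ differ by one exchange. In both cases $I'-\{1\}\subset I$. So the gradient of $\alpha_1$ at $x$ is a standard basis vector. $\square$

**(1.3.3) Lemma.** *Let $A$ be fine, and let $\tilde{\mathcal Y}$ be the family defined by $\phi_0,\dots,\phi_k$. On $\tilde{\mathcal Y}_{\Omega_A}$ the bundle $S$ has an equivariant filtration by subbundles with quotients $\mathcal O(-\alpha_j)$.*

*Proof:* For $k=1$ there is nothing to prove. Otherwise consider the family $\mathcal Y'$ defined by $\phi_0$ and $\phi_1$. Besides $f$, it has a morphism $f_1$ to $P(\Lambda^{k-1}K^{n-1})$ given by the coordinates with $1\in I$.

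At a vertex $x$ of its fiber decomposition, some member of $M(w,x)$ contains $1$. Otherwise $x_1$ could be varied without changing either set of minimizers. So the open set on which some coordinate of $f$ with $1\in I$ is nonzero meets every component of every fiber.

On this open subset of $\mathcal Y'_{\Omega_A}$ the map $f_1$ is $f$ followed by $L\mapsto L\cap K^{n-1}$. Here $K^{n-1}$ is the hyperplane on which the first coordinate vanishes. Thus $(f,f_1)$ maps this open subset into the variety of flags $L'\subset L$ with $L'\subset K^{n-1}$. By (0.1.4c) it maps all of $\mathcal Y'_{\Omega_A}$ there.

We obtain a subbundle $S'\subset S$ of corank one. Comparing determinants gives $S/S'=\mathcal O(-\alpha_1)$. By (0.1.4b), $\Omega_A$ lies in the corresponding scheme for the functions $z_I$ with $1\in I$, and $S'$ is pulled back from the tautological bundle for those functions. Induction on $k$ finishes the proof. $\square$

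## Chapter 2. REMOVING A HYPERPLANE.

### (2.1) Passage to a flag variety.

(2.1.1) Let $2\le k\le n-2$ and $m=n-1$. Put
$$w^-_I=w_I\quad(I\subset[m],\ |I|=k),\qquad w^+_J=w_{J\cup\{n\}}\quad(J\subset[m],\ |J|=k-1).$$
A base $A$ for $G(k,n)$ is in this way a base for $G^-=G(k,m)$ and for $G^+=G(k-1,m)$. We mark the associated objects with the signs $\mp$. The superscript $-$ corresponds to deleting the last hyperplane, and $+$ to restricting to it.

Let $A'\supset A^{\rm mat}$ be the open subvariety over which both $w^-$ and $w^+$ are matroidal, and put
$$\Omega'=\Omega^-_A\cap\Omega^+_A\subset A'.$$
Let $\bar H=(K^*)^m/K^*$, with real cocharacter space $\bar{\mathfrak h}$. Let $\bar\pi:\bar{\mathcal Y}\to A'$ be the $\bar H$-family defined by $\phi^-$ and $\phi^+$.

(2.1.2) We have $\phi=\min(\phi^-,\phi^++x_n)$. The *wall*
$$x_n=\phi^--\phi^+$$
is the support of a subfan of the fan of $\mathcal Y$. Since it is the graph of an integral function, this subfan is isomorphic to the fan of $\bar{\mathcal Y}$. In particular $\bar{\mathcal Y}$ satisfies (0.1.3), and it is saturated by the proof of (1.1.3).

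All vertices of $\Delta_w$ lie on the wall. So $\mathcal Y$ is saturated over $A'$ too. The open subvariety $\mathcal Y^\circ$ given by the wall meets all components of all fibers, and is a $K^*$-torsor over $\bar{\mathcal Y}$.

Write a point of $\mathbb P$ as $p+q\wedge e_n$. Then $\mathcal Y^\circ$ is the preimage of $\mathbb P^\circ=\{p\ne0,\ q\ne0\}$, which is a $K^*$-torsor over $\mathbb P^-\times\mathbb P^+$. The smooth variety $G\cap\mathbb P^\circ$ is the preimage of the flag variety $\mathrm{Fl}\subset G^-\times G^+$. This is the zero scheme of the canonical regular section $\theta$ of $\mathcal Hom(S^+,Q^-)$.

Thus $N$ is, on $G\cap\mathbb P^\circ$, the pullback of the normal bundle $\bar N$ of $\mathrm{Fl}$ in $\mathbb P^-\times\mathbb P^+$, and
$$0\to\mathcal Hom(S^+,Q^-)\to\bar N\to N^-\oplus N^+\to0.\tag{2.1.3}$$

**(2.1.4) Proposition.** *a) $\Omega_A$ is the largest closed subscheme of $\Omega'$ over which $\theta$ vanishes on $\bar{\mathcal Y}$.*

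*b) For every affine $\Omega_A$-scheme $B$, restriction to $\mathcal Y^\circ$ gives isomorphisms*
$$H^i(\mathcal Y_B,N)^H\cong H^i(\bar{\mathcal Y}_B,\bar N)^{\bar H}.$$

*Proof:* a) Let $B$ be an $A'$-scheme. By (0.1.4c), $\mathcal Y_B$ maps into $G$ if and only if $\mathcal Y^\circ_B$ does. This means that $\bar{\mathcal Y}_B$ maps into $\mathrm{Fl}$. By (0.1.4b), $\bar{\mathcal Y}_B$ maps into $G^-\times G^+$ if and only if $B$ maps into $\Omega'$.

b) We may assume that $B$ lies over a chart $A_\sigma$. Cover $\mathcal Y$ by the open sets $U_I$ on which the Plücker coordinate $p_I$ is nonzero. It suffices to show that restriction to $\mathcal Y^\circ$ preserves invariant cohomology on each intersection $U_{I_0}\cap\dots\cap U_{I_r}$. This intersection is the chart of the cone $\tau$ on which all of $I_0,\dots,I_r$ are minimizers.

If some of these sets contain $n$ and some do not, the chart already lies in $\mathcal Y^\circ$.

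Suppose none contains $n$, and put $I=I_0$. The bundle $N$ has the basis $\partial/\partial(p_J/p_I)$, where $|J-I|\ge2$. So it is the direct sum of the equivariant line bundles $\mathcal O(x_I-x_J)$. Lowering $x_n$ until the wall is reached retracts $\tau$ onto its intersection with the wall, and does not decrease $x_I-x_J$. Lemma (0.2.1) applies.

If all the sets contain $n$, raise $x_n$ instead. $\square$

### (2.2) Retraction to a tropical line.

From now on $k$ is $2$ or $3$. In this section $A$ is fine.

(2.2.1) Let $\alpha_1,\dots,\alpha_k$ be the roots of $w^-$, and $\beta_1,\dots,\beta_{k-1}$ the roots of $w^+$. For $l\in[m]$ put
$$\delta_l(w,x)=\min_{J\ni l}\,(w_J^++x_J)-\phi^+(w,x)\ \ge 0.$$
Let $\tilde\pi:\tilde{\mathcal Y}\to A'$ be a saturated family, as in (1.1.5), which refines $\bar{\mathcal Y}$ and on whose cones all these functions are linear. By (0.1.4b), the cohomology of a bundle on $\bar{\mathcal Y}_B$ can be computed on $\tilde{\mathcal Y}_B$.

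For a function $\psi$ on the fan of $\tilde{\mathcal Y}$ as in (0.1.1), put
$$R(\psi)=R\tilde\pi_*(\mathcal O(\psi))^{\bar H}.$$
This is a perfect complex on $A'$. It is equivariant for the torus of $A$ and commutes with base change.

(2.2.2) The *tropical linear space* of $w^+$ is
$$\Gamma_w=\{x\in\bar{\mathfrak h}:\ \delta_1=\dots=\delta_m=0\}.$$
It consists of those $x$ for which the matroid $M^+(w,x)$ has no loops. A loopless matroid of rank $k-1$ has at most $k-1$ connected components. Hence $\dim\Gamma_w\le k-2\le1$.

Let $\rho_l$ be the homotopy which lowers $x_l$ by $t\delta_l(w,x)$, for $0\le t\le1$. It retracts the whole space onto $\{\delta_l=0\}$. Along it $\phi^+$ is constant and every minimizer remains a minimizer. Therefore $\rho_1,\dots,\rho_m$, performed in succession, retract $\bar{\mathfrak h}$ onto $\Gamma_w$, continuously in $w$. In particular $\Gamma_w$ is a tree for $k=3$ and a point for $k=2$.

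By (1.3.2), no $\alpha_j$ and no $\beta_i$ increases along this retraction. The sum of the $\beta_i$ equals $\phi^+-w^+_{[k-1]}$ and stays constant, so each $\beta_i$ stays constant. We conclude:

*The functions $\beta_i-\alpha_j$ do not decrease along the retraction onto $\Gamma_w$.*

**(2.2.3) Lemma.** *For every fiber $Y$ of $\tilde\pi$ and every $r\ge2$,*
$$H^r(Y,\mathcal O(\beta_i-\alpha_j))^{\bar H}=0.$$

*Proof:* The $\delta_l$ are non-negative and linear on cones, so the $\Gamma_w$ form the support of a subfan. By (0.2.1) and (2.2.2) we may replace $Y$ by the corresponding open subset $U$. Its orbits are indexed by the vertices and the edges, bounded or not, of a subdivision of $\Gamma_w$.

The orbits of the vertices form an affine open subset of $U$. Its complement $Z$ is the disjoint union of the orbits of the edges. Each of these is closed in its affine chart. Its complement in the chart consists of one or two open orbits, and is affine too.

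So the local cohomology of a coherent sheaf along $Z$ vanishes in degrees at least $2$. The same then holds for its cohomology on $U$. $\square$

**(2.2.4) Lemma.** *Over $\Omega'$, for each $l\in[m]$,*
$$R\bar\pi_*\big(\mathcal Hom(S^+,\mathcal O\,e_l)\big)^{\bar H}=\mathcal O.$$

*Proof:* Renumbering the coordinates only changes signs of the $z_I$, so we may take $l=1$. By (1.3.3) the bundle has a filtration with quotients $\mathcal O(\beta_i-x_1)$.

We have $\beta_1-x_1=-\delta_1$. Apply (0.2.1), with the retraction $\rho_1$, to $\mathcal O$ and to $\mathcal O(-\delta_1)$. The inclusion $\mathcal O\subset\mathcal O(-\delta_1)$ is an isomorphism on the open subvariety given by $\{\delta_1=0\}$. Hence $R(-\delta_1)=R(0)$, which is $\mathcal O$ by (0.1.4b).

For $k=3$ there is also the function $\beta_2-x_1=\phi_1^+-w^+_{12}-x_1$. It is a minimum of linear functions, and tends to $+\infty$ as $x_1\to-\infty$. So for every linear function $\mu$ of $w$, the set $\{\beta_2-x_1>\mu\}$ in $\sigma\times\bar{\mathfrak h}$ is convex and nonempty. By (0.1.2), $R(\beta_2-x_1)=0$. $\square$

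**(2.2.5) Proposition.** *On every fiber of $\bar\pi$ over $\Omega'$, the bundle $\mathcal Hom(S^+,Q^-)$ has no higher invariant cohomology. Hence*
$$F=\big(\bar\pi_*\mathcal Hom(S^+,Q^-)\big)^{\bar H}$$
*is a vector bundle on $\Omega'$, and $\Omega_A$ is the zero scheme of its section $\theta$. In the $K$-group of $\Omega'$,*
$$[F]=m[\mathcal O]-\sum_{i,j}[R(\beta_i-\alpha_j)].\tag{2.2.6}$$
*The rank of $F$ is $(k-1)(m-k)$.*

*Proof:* Consider the sequence
$$0\to\mathcal Hom(S^+,S^-)\to\mathcal Hom(S^+,\mathcal O\otimes K^m)\to\mathcal Hom(S^+,Q^-)\to0.$$
By (1.3.3) the left term has a filtration with quotients $\mathcal O(\beta_i-\alpha_j)$. So it has no invariant cohomology in degrees at least $2$, by (2.2.3). The middle term has none in positive degrees, by (2.2.4). This gives the vanishing and (2.2.6). Since $F$ commutes with base change, (2.1.4a) identifies the zero scheme of $\theta$.

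The variety $A'$ is connected, so the rank of $R(\psi)$ can be computed over its torus, that is, at $w=0$. For $\psi=\beta_i-\alpha_j$, formula (0.1.2) and the retraction show that this rank is $1$ minus the number of components of $\{\psi>0\}$ in $\Gamma_0$.

For $k=2$ each of the two ranks is $1$, so $\operatorname{rk}F=m-2$.

For $k=3$ the tree $\Gamma_0$ consists of the $m$ rays spanned by the vectors $-e_l$. On each ray exactly one $\alpha_j$ and exactly one $\beta_i$ has slope $-1$, and the other roots vanish. So on each ray exactly one of the six functions $\beta_i-\alpha_j$ is positive. The six ranks add up to $6-m$, and $\operatorname{rk}F=2(m-3)$. $\square$

### (2.3) The virtual class.

**(2.3.1) Theorem.** *Let $k\le3$, and let $A$ be any base. Then $H^i(Y,N)^H=0$ for all $i>0$ and all fibers $Y$ over $\Omega_A$. Consequently $E=(\pi_*N)^H$ is an obstruction bundle for $\Omega_A\subset A$. Its rank is $c(k,n)$. If $2\le k\le n-2$ and $A$ is fine, there is an exact sequence on $\Omega_A$*
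$$0\to F\to E\to E^-\oplus E^+\to0.\tag{2.3.2}$$

*Proof:* If $k=1$ or $k=n-1$, then $G=\mathbb P$ and $N=0$. Otherwise we use induction on $n$, and may assume that $A$ is fine.

By (2.1.4b) we can replace $N$ by $\bar N$. In (2.1.3), the left term has no higher invariant cohomology by (2.2.5). The right term has none by induction and (0.1.4b). This proves the vanishing and gives (2.3.2). Lemma (1.2.1) now applies. Finally,
$$c(k,n)=c(k,m)+c(k-1,m)+(k-1)(m-k).\qquad\square$$

(2.3.3) Take $A=\mathcal A$, and let $i:\Omega\subset\mathcal A$ be the embedding. We define
$$[\Omega]^{\rm vir}=i^![\mathcal A],\qquad \mathbf t_{k,n}=i_*i^!\in A^{c(k,n)}(\mathcal A),$$
where $A^*$ is the operational Chow ring. The dimension of the virtual class is
$$\binom nk-n-c(k,n)=(k-1)(n-k-1)=\dim X(k,n).$$
Over the torus $E$ is the normal bundle of $X(k,n)$. So $[\Omega]^{\rm vir}-[\overline X]$ is supported on the boundary. The definition of $E$ uses no ordering of $[n]$, so both classes are $S_n$-invariant. Theorem A is proved.

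(2.3.4) By Fulton and Sturmfels [6], the operational Chow ring of a complete toric variety is the ring of balanced integral weights on its fan. In particular it does not depend on $K$. Here the weight of a cone $\sigma$ of dimension $\dim X(k,n)$ is
$$\mathbf t_{k,n}(\sigma)=\deg\, i^![\overline{O_\sigma}].$$
By (1.1.3) it vanishes unless $\sigma$ belongs to the Dressian. For any base $A$, the operation $i_*i^!$ of $\Omega_A\subset A$ is the pullback of $\mathbf t_{k,n}$.

## Chapter 3. THE FORMULA FOR THE VIRTUAL CLASS.

### (3.1) The piecewise polynomial $P_{k,n}$.

(3.1.1) Let $\psi$ be a piecewise linear function on a tree. For $y\in\mathbb R$ put
$$\nu_\psi(y)=b_0\{\psi\ge y\}-b_0\{\psi>y\},$$
where $b_0$ is the number of connected components. This is zero unless $y$ is the value of $\psi$ at a vertex or a break point. For instance, a strict local maximum contributes $1$, and a vertex from which $\psi$ increases in two directions and decreases in the others contributes $-1$.

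Let $D$ be the set of $w$ for which $w^-$ and $w^+$ are both matroidal. For $w\in D$, restrict the functions $\beta_i-\alpha_j$ of (2.2.1) to the tree $\Gamma_w$, and write $\nu_{ij}$ for $\nu_{\beta_i-\alpha_j}$. Define
$$P_{k,n}(w)=\text{the coefficient of }T^{(k-1)(n-k-1)}\text{ in }\ \prod_{i=1}^{k-1}\prod_{j=1}^{k}\prod_{y\in\mathbb R}(1+yT)^{-\nu_{ij}(y)}.\tag{3.1.2}$$

(3.1.3) The equivariant Chow ring of a smooth toric variety is the ring of integral piecewise polynomials on its fan [18]. We normalize this identification so that $c_1(\mathcal O(\psi))=\psi$. Forgetting equivariance, a piecewise polynomial gives an ordinary Chow class. The ring is the Stanley–Reisner ring of the fan, so a piecewise polynomial on a subfan always extends to the whole fan.

**(3.1.4) Proposition.** *For a fine base, $P_{k,n}$ is a piecewise polynomial on the fan of $A'$. Its class restricts to $c_{\rm top}(F)$ on $\Omega'$.*

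*Proof:* Let $\psi=\beta_i-\alpha_j$. We evaluate the equivariant Chern classes of $R(\psi)$ at a lattice point $w$ of the fan of $A'$. To do so, pull back by the toric morphism $\operatorname{Spec}K[t]\to A'$ given by $w$. We get a perfect complex of graded $K[t]$-modules.

By (0.1.4a) and (0.1.2), the Euler characteristic of its part of degree $y\in\mathbb Z$ is
$$1-\chi\{x\in\bar{\mathfrak h}:\psi(w,x)>y\}.$$
By (2.2.2) this equals
$$h(y)=1-b_0\{x\in\Gamma_w:\psi(w,x)>y\}.$$

The module $t^yK[t]$ has dimension one in each degree at least $y$, and its first Chern class is $y$. So the class of our complex is the sum of the classes of these modules with multiplicities $h(y)-h(y-1)$.

The family is saturated, so $\psi$ takes integer values at all vertices of $\Gamma_w$. Hence $\{\psi>y-1\}$ retracts onto $\{\psi\ge y\}$, and $h(y)-h(y-1)=\nu_\psi(y)$. The total Chern class of $R(\psi)$ therefore has the value
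$$\prod_y(1+yT)^{\nu_\psi(y)}$$
at $w$. By homogeneity the same holds for rational $w$. It holds for real $w$ because the coefficients of both sides are polynomial on each rational cone on which the order of the values of $\psi$ at the vertices is fixed.

The proposition now follows from (2.2.6) and the formula for the rank of $F$. $\square$

### (3.2) The recursion.

**(3.2.1) Theorem.** *Let $k=2$ or $3$ and $n\ge k+2$. Let $A$ be a fine projective refinement of $\mathcal A_{k,n}$. Denote by $\mathbf t^-$ and $\mathbf t^+$ the pullbacks to $A$ of $\mathbf t_{k,n-1}$ and $\mathbf t_{k-1,n-1}$ under $w\mapsto w^-$ and $w\mapsto w^+$. Then in $A^*(A)$*
$$\mathbf t_{k,n}=P_{k,n}\cdot\mathbf t^-\cdot\mathbf t^+,$$
*for any extension of $P_{k,n}$ to the fan of $A$. Together with $\mathbf t_{1,n}=\mathbf t_{n-1,n}=1$, this determines $\mathbf t_{k,n}$. In particular $\mathbf t_{k,n}$ is independent of $K$.*

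*Proof:* Let $i^\pm:\Omega_A^\pm\subset A$, $i':\Omega'\subset A$ and $j:\Omega_A\subset\Omega'$ be the embeddings.

The bundle $E^-\oplus E^+$ is an obstruction bundle for $i'$. The embedding $\Omega'\subset\Omega_A^-$ is a base change of $i^+$. So (0.3.2) gives $i'^!=(i^+)^!(i^-)^!$. Since virtual pullback commutes with pushforward, $i'_*i'^!=\mathbf t^-\mathbf t^+$.

Next, the sequence (2.3.2) satisfies the hypothesis of (0.3.2). Indeed, the map $(N^\pm)^*\to\bar N^*$ simply regards an equation of $G^\pm$ as an equation of $\mathrm{Fl}$, and all the maps to conormal sheaves in (1.2.1) are given by pulling back equations. Hence $i^!=j^!i'^!$.

By (2.2.5), (3.1.4) and the projection formula, for every cycle $\zeta$ on $A$,
$$i_*i^!\zeta=i'_*\big(c_{\rm top}(F)\cap i'^!\zeta\big)=P_{k,n}\cap i'_*i'^!\zeta=P_{k,n}\,\mathbf t^-\mathbf t^+\cap\zeta.$$

Pullback of balanced weights to a refinement is injective. Neither the fans nor $P_{k,n}$ involve $K$. Induction on $n$ finishes the proof. $\square$

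This proves Theorem B.

**(3.2.2) Corollary.** *For every $\gamma\in A^{2n-8}(\mathcal A_{3,n})$,*
$$\int_{[\Omega]^{\rm vir}}\gamma=\deg(\gamma\cdot\mathbf t_{3,n}).$$
*This number is independent of $K$, and is computed by (3.2.1) in the Chow ring of a toric variety.*

The corollary applies, for example, to products of cross-ratio conditions. Each octahedral face of the hypersimplex gives a toric morphism $\mathcal A\to\mathcal A_{2,4}=P^2$, and its restriction to $X(3,n)$ is the cross-ratio of four points on one of the lines.

**(3.2.3) Example.** Let $k=2$ and $n=4$. Then $\Gamma_w$ is the point $x_l=-w_{l4}$, and $P_{2,4}$ is the value of $\alpha_1+\alpha_2-2\beta_1$ there. Up to a linear function this is
$$\min(w_{12}+w_{34},\ w_{13}+w_{24},\ w_{14}+w_{23}).$$
We recover the class of the Plücker relation, as we must.

**(3.2.4) Remark.** The right side of (3.2.1) depends on an ordering of $[n]$. We do not know a combinatorial proof that the result is symmetric.

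## Chapter 4. SMOOTHING AND REALIZABILITY.

In this chapter $k=3$, $d=2n-8$ and $c=c(3,n)$. Cones are taken in the secondary fan, that is, modulo the $n$-dimensional lineality space. We put $\Omega_\sigma=\Omega\cap O_\sigma$. This is the scheme of stable line arrangements whose matroid decomposition is given by $\sigma$.

### (4.1) Strata of the expected dimension.

Choose a splitting $\mathcal A_\sigma=O_\sigma\times C_\sigma$, where $C_\sigma$ is an affine toric variety of dimension $\dim\sigma$ with a fixed point.

**(4.1.1) Theorem.** *a) Every component of $\Omega$ has dimension at least $d$. Every component of $\Omega_\sigma$ has dimension at least $d-\dim\sigma$.*

*b) Suppose $\Omega_\sigma$ has dimension $d-\dim\sigma$ at a point $a$. Then near $a$ the scheme $\Omega$ is flat over $C_\sigma$, is Cohen–Macaulay, and coincides with $\overline X$.*

*Proof:* By (2.3.1) and Nakayama's lemma, $\Omega$ is locally defined by $c$ equations. We have $\dim\mathcal A=c+d$ and $\dim O_\sigma=c+d-\dim\sigma$. This gives a).

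In b), the $c$ equations form a regular sequence at $a$ on the fiber $O_\sigma$ of the smooth morphism $\mathcal A_\sigma\to C_\sigma$. So $\Omega$ is flat over $C_\sigma$ near $a$, with complete intersection fibers. Since $C_\sigma$ is Cohen–Macaulay, so is $\Omega$.

By flatness, every component through $a$ dominates $C_\sigma$, and hence meets the torus. There $\Omega$ is the smooth irreducible variety $X(3,n)$. So $\Omega$ is reduced and equal to $\overline X$ near $a$. $\square$

**(4.1.2) Remark.** In characteristic zero and for $n\le7$, the results of [3,9] show that every nonempty stratum has the expected dimension. In these cases $[\Omega]^{\rm vir}=[\overline X]$, and (3.2.1) computes the class of the Chow quotient itself.

### (4.2) Maximal cones of the Dressian.

The *tropical Grassmannian* over $K$ is the tropicalization of $X(3,n)$, with its usual multiplicities.

**(4.2.1) Theorem.** *Let $\sigma$ be a maximal cone of $\mathrm{Dr}(3,n)$. Then $\Omega_\sigma$ is finite.*

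*a) If $\dim\sigma<d$, then $\Omega_\sigma$ is empty.*

*b) If $\dim\sigma=d$, then the length of $\Omega_\sigma$ and the multiplicity of $\sigma$ in the tropical Grassmannian both equal $\mathbf t_{3,n}(\sigma)$. So they do not depend on $K$. The cone lies in the tropical Grassmannian if and only if $\mathbf t_{3,n}(\sigma)\ne0$.*

*Proof:* By (1.1.3) and maximality, $\Omega_\sigma=\Omega\cap\overline{O_\sigma}$. This scheme is complete and affine, hence finite. Part a) follows from (4.1.1a).

In b) we have $\dim O_\sigma=c$. So $\Omega_\sigma\subset O_\sigma$ is a regular embedding of codimension $c$, and $i^![\overline{O_\sigma}]=[\Omega_\sigma]$. Thus its length is $\mathbf t_{3,n}(\sigma)$.

Let $w$ be a lattice point in the relative interior of $\sigma$, and let $T_\sigma$ be the torus of $C_\sigma$. Pull back $\Omega\cap\mathcal A_\sigma$ along
$$\mathbb A^1\times T_\sigma\to C_\sigma,\qquad (t,u)\mapsto t^wu.$$
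The fiber over $t\ne0$ is the translate $t^{-w}X(3,n)$. The fiber over $t=0$ is $\Omega_\sigma\times T_\sigma$, and along it the family is flat by (4.1.1b). So $\Omega_\sigma\times T_\sigma$ is the initial degeneration of $X(3,n)$ at $w$.

By definition, $w$ lies in the tropicalization when this scheme is nonempty, and the multiplicity is then the length of $\Omega_\sigma$. Independence of $K$ follows from (3.2.1). $\square$

**(4.2.2) Theorem.** *Let $w\in\mathrm{Dr}(3,n)$ be trivalent, and let $\sigma$ be the cone containing $w$ in its relative interior. Then $\dim\sigma\ge d$. If $\dim\sigma=d$, then $\sigma$ lies in the tropical Grassmannian over every algebraically closed field.*

*Proof:* In rank three, a cone of the Dressian is determined by the terms which attain the minimum in the three-term relations ([9], §4). In the interior of a larger cone these sets of terms can only shrink, and they must keep at least two elements. So $\sigma$ is maximal.

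If a cell of the decomposition had the uniform matroid $U_{2,4}$ as a minor, it would contain an undivided octahedral face of the hypersimplex. On that face the three terms of the Plücker relation would be equal. So no cell has such a minor. By Tutte's theorem [22], all cells are binary matroids.

Now take $K=\overline{\mathbb F}_2$, and let $a$ be the identity point of the torus $O_\sigma$. The orbit in its fiber corresponding to a cell $M$ is mapped to the $H$-orbit of the vector with coordinates $1$ on the bases of $M$ and $0$ elsewhere. This is the Plücker vector of a representation of $M$ over $\mathbb F_2$. Hence $a\in\Omega_\sigma$.

By (4.2.1a), $\dim\sigma\ge d$. If equality holds, (4.2.1b) over this field gives $\mathbf t_{3,n}(\sigma)>0$. Applying (4.2.1b) over an arbitrary field finishes the proof. $\square$

Theorems (4.1.1), (4.2.1) and (4.2.2) together give Theorem C.
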